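\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Scalar curvature rigidity in arbitrary codimension]{Scalar curvature rigidity for maps to spheres and symmetric spaces in arbitrary codimension}
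\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Llarull's constant is universal. Fix a homotopy class of maps from a closed manifold of any dimension to $S^k$. If the existence of a $1$-Lipschitz representative imposes any upper bound at all on the minimum of the weighted scalar curvature, then it imposes the bound $k(k-1)$, and equality occurs only for the product of $S^k$ with a Ricci-flat manifold. No spin structure, index or torus factor is needed, and $S^k$ may be replaced by any symmetric space of compact type. The reason is a pointwise stretching theorem: at a cost of $\tr_g f^*\Ric$ in weighted scalar curvature, one can enlarge the metric so that $f$ becomes homotopic to a map with arbitrarily small Lipschitz constant. Applications include a sharp rigidity theorem for all homotopically nontrivial maps $M^n\to S^{n-1}$ and width inequalities for bands in every dimension.
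\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Obstructions to positive scalar curvature come in two strengths. Some are coarse: the theorems of Schoen--Yau \cite{SY79} and Gromov--Lawson \cite{GL80} on the torus express that a manifold with $R\ge1$ cannot be very large in too many directions. Others are exact. Llarull \cite{Llarull} proved that a $1$-Lipschitz map of nonzero degree from a closed spin $k$-manifold with $R\ge k(k-1)$ to the unit sphere $S^k$ is an isometry. Listing \cite{Listing} gave a pointwise form of this inequality. The spin hypothesis in Llarull's theorem was removed by Cecchini--Wang--Xie--Zhu \cite{CWXZ} for $k=4$, and by Wang--Wang--Xie--Zhu \cite{WWXZ} for all $k$.

For maps $M^n\to S^k$ with $n>k$, exact results have come from two sources. One is index theory. It needs a spin condition and a nonvanishing index, and it also treats symmetric and product targets; see \cite{GS02,Tony,RT26,LZ26,Sym26}. The other is slicing along $n-k$ torus directions. In this way Chow \cite{Chow} proved rigidity for maps of nonzero degree to $S^k\times\T^{n-k}$ when $M$ is spin and $n\le7$. G.~Zhu \cite{GZhu} removed both restrictions when the spherical component is $1$-Lipschitz. In each case the proof of the sharp constant is tied to the particular obstruction carried by the extra dimensions. This leaves open which topology in those dimensions makes the sphere rigid, and whether a weaker obstruction could lead to a larger constant.

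We prove that every coarse obstruction is automatically exact. Throughout, $M$ and $N$ are connected and $\dim M\ge2$. As in \cite{Chow}, we allow a weight $e^\psi$, and we write
\[
R_{g,\psi}=R_g-2\Delta_g\psi-|D\psi|_g^2 .
\]
A map $f:M\to N$ between closed manifolds is called \emph{flexible} if, for every $\eps>0$, there are a metric $g'$, a function $\psi'$ and a smooth map $f'$ homotopic to $f$ such that $R_{g',\psi'}\ge1$ and $f'$ is $\eps$-Lipschitz for $g'$. This property does not depend on the metric of $N$. By scaling, $f$ is not flexible precisely when $\min R_{g,\psi}$ has some finite upper bound among all $(g,\psi)$ for which $f$ is homotopic to a $1$-Lipschitz map. The projection $S^k\times S^2\to S^k$ is an example of a flexible map.

\begin{maintheorem}\label{thm:rigid}
Let $(M,g)$ be a closed Riemannian manifold and $\psi\in C^\infty(M)$. Let $N$ be a compact symmetric space with positive Ricci curvature. Let $f:M\to N$ be a smooth map, and assume that
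\begin{itemize}
\item $f$ is $1$-Lipschitz,
\item $R_{g,\psi}\ge R_N$,
\item $f$ is not flexible.
\end{itemize}
Then $\psi$ is constant, and $f$ is locally the projection of a Riemannian product with Ricci-flat fibers. If $N$ is simply connected, then $(M,g)$ is isometric to $N\times F$ with $F$ Ricci-flat, and $f$ is the projection onto $N$.
\end{maintheorem}

Thus for each homotopy class of maps to $S^k$, $k\ge2$, the optimal upper bound is either at most $k(k-1)$ or infinite. Behind this gap is the following deformation theorem, which has no topological hypothesis.

\begin{maintheorem}\label{thm:stretch}
Let $(M,g)$ be a closed Riemannian manifold, $N$ a compact symmetric space, and $f:M\to N$ a smooth map. Let $\psi\in C^\infty(M)$ and $\sigma\in C^0(M)$ satisfy
\[
R_{g,\psi}>\tr_g f^*\Ric_N+\sigma .
\]
Then for every $\eps>0$ there are a smooth metric $g'\ge g$, a smooth function $\psi'$ and a smooth map $f'$ homotopic to $f$ such that $f'$ is $\eps$-Lipschitz for $g'$ and
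\[
R_{g',\psi'}>\sigma\quad\text{at every point of }M.
\]
\end{maintheorem}

For $N=S^k\times\T^m$ the cost $\tr_g f^*\Ric_N$ is $k-1$ times the energy density of the spherical component. It is at most $k(k-1)$ if that component is $1$-Lipschitz.

Our method replaces slices by graphs, which are smooth in every dimension. The use of graphs to change a metric while controlling its scalar curvature goes back to Schoen and Yau's work on Jang's equation \cite{SY81}. The closest precedent is the work of OpenAI on Urysohn width \cite{OAI1,OAI2}. There a metric is repeatedly enlarged along differentials of functions, with the weighted measure held fixed, at a dimensional cost; see also Wang--Zhu \cite{WZ26}. Our tangent barrier is that of Gromov's $\mu$-bubbles \cite{Gro23}. The ingredient added here is to enlarge the metric along $1$-forms which are \emph{not closed}, namely the pullbacks of the Killing forms of $N$, each corrected by an exact form. The graphs then lie in Kaluza--Klein metrics, and the twisting of these metrics costs exactly the curvature of $N$. The correcting functions are used to move $f$ by isometries of $N$. A log-determinant inequality allows the process to be repeated until the Lipschitz constant is as small as we wish.

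Theorems \ref{thm:rigid} and \ref{thm:stretch} are proved using only classical results. To apply them one needs a coarse obstruction. The width theorem of \cite{OAI2,OAI3} gives the following.

\begin{maintheorem}\label{thm:homotopy}
Let $M$ be a closed manifold of dimension $n\ge3$, let $N$ be as in Theorem \ref{thm:rigid}, and let $m\ge0$. Suppose that $(f,\varphi):M\to N\times\T^m$ is a smooth map which does not factor, up to homotopy, through a simplicial complex of dimension at most $n-2$. Then $f$ is not flexible, so Theorem \ref{thm:rigid} applies whenever $f$ is $1$-Lipschitz and $R_{g,\psi}\ge R_N$.

In particular, if $R_g\ge(n-1)(n-2)$, then every smooth $1$-Lipschitz map $(M^n,g)\to S^{n-1}$ is null-homotopic, unless it is the projection of a Riemannian product $S^{n-1}\times S^1$.
\end{maintheorem}

The hypothesis holds if $(f,\varphi)$ is nonzero on $H_n$ or on $H_{n-1}$, with any coefficients. The case of nonzero degree recovers Llarull's theorem without spin \cite{WWXZ} and the sphere--torus splitting of \cite{GZhu}. In the last assertion $M$ may be simply connected and non-spin, so that there is neither a circle to slice along nor a spinor bundle.

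Since Theorem \ref{thm:stretch} is pointwise, it also applies to manifolds with boundary. We obtain the following extension of Gromov's band inequality \cite{Gro18}.

\begin{maintheorem}\label{thm:band}
Let $N$ be an oriented compact symmetric space of dimension $n\ge2$. Let $(M^{n+1},g)$ be compact and oriented, with $\partial M=\partial_-M\sqcup\partial_+M$. Let $(f,\varphi):M\to N\times[-1,1]$ be a smooth map of nonzero degree with $\varphi=\pm1$ on $\partial_\pm M$, and let $\sigma>0$ be a constant.
\begin{enumerate}[(i)]
\item If $R_g\ge\tr_g f^*\Ric_N+\sigma$, then
\[
\dist(\partial_-M,\partial_+M)\le2\pi\sqrt{\frac{n}{(n+1)\sigma}} .
\]
\item If $R_{g,\psi}\ge\tr_g f^*\Ric_N+\sigma$ for some $\psi\in C^\infty(M)$, then
\[
\dist(\partial_-M,\partial_+M)\le\frac{2\pi}{\sqrt\sigma}.
\]
\end{enumerate}
\end{maintheorem}

For $N=S^{n-m}\times\T^m$ these are the constants found in \cite{Chow} for spin bands of dimension at most $7$. A weighted width estimate for such targets in all dimensions appears in \cite{GZhu}.

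\begin{remark}
Our hypotheses control $|df|^2$. The theorems of \cite{Llarull,Chow} also cover area non-increasing maps from spin manifolds. We do not prove the non-spin version of that statement.
\end{remark}

\begin{remark}
The weight can be removed from the conclusion of Theorem \ref{thm:stretch} in the following sense. If $n=\dim M$, the metric $e^{2\psi/(n-1)}g$ has scalar curvature at least $e^{-2\psi/(n-1)}R_{g,\psi}$. Hence, if $f:M\to S^k$ satisfies $R_g>(k-1)|df|_g^2$ for one metric $g$, then for every constant $C$ there are a metric $\hat g$ and a map $f'$ homotopic to $f$ with $R_{\hat g}>C|df'|^2_{\hat g}$.
\end{remark}

\section{Twisted weighted graphs}\label{sec:graphs}

In Lemma \ref{lem:identity} we compute how the weighted scalar curvature changes when a metric is enlarged along a $1$-form. In Proposition \ref{prop:exist} we correct a given form by an exact one so that this change has a lower bound independent of the geometry of $M$.

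In this section $(M,g)$ is closed and $\psi\in C^\infty(M)$. We write $\dv_\psi V=\dv V+V(\psi)$. The norm of a $2$-form is given by $|\Omega|^2=\sum_{i<j}\Omega(e_i,e_j)^2$ in an orthonormal frame.

\begin{definition}
For a smooth $1$-form $b$ on $M$, put
\[
W=\sqrt{1+|b|_g^2},\qquad V=W^{-1}b^\sharp,\qquad h=\dv_\psi V.
\]
The \emph{stretching of $(g,\psi)$ along $b$} is the pair
\[
g^b=g+b\otimes b,\qquad \psi^b=\psi-\log W.
\]
\end{definition}

Note that $\det g^b=W^2\det g$. The metric $g^b$ is induced on $\Sigma=M\times\{0\}$ by the metric
\[
\bar g=g+(dt-b)^2\quad\text{on }M\times\mathbb R .
\]
We extend functions on $M$ to be independent of $t$. Let $\nu$ be the unit normal of $\Sigma$ in the direction of increasing $t$, and let $A$ be the second fundamental form of $\Sigma$.

\begin{lemma}\label{lem:identity}
The function $u=W^{-1}$ satisfies
\begin{equation}\label{eq:jacobi}
uV(h)=-\Delta_\Sigma u-\langle D_\Sigma\psi,D_\Sigma u\rangle-\big(|A|^2+(\Ric_{\bar g}-\bar D^2\psi)(\nu,\nu)\big)u .
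\end{equation}
Moreover,
\begin{equation}\label{eq:identity}
R_{g^b,\psi^b}=R_{g,\psi}-\tfrac12|db|_g^2+h^2+2V(h)+|A|^2+|D_\Sigma\log u|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The projection $(M\times\mathbb R,\bar g)\to(M,g)$ is a Riemannian submersion whose fibers are geodesics tangent to the unit Killing field $\partial_t$. Therefore $\bar\Delta\psi=\Delta_g\psi$ and $|\bar D\psi|=|D\psi|_g$. O'Neill's formula \cite[Chapter 9]{Besse} gives $R_{\bar g}=R_g-\frac12|db|^2$. Hence
\begin{equation}\label{eq:kk}
R_{\bar g,\psi}=R_{g,\psi}-\tfrac12|db|^2 .
\end{equation}

Since $dt=(dt-b)+b$, we have $|dt|_{\bar g}=W$. The unit normal of the level sets of $t$ is $\nu=u\,\partial_t+\tilde V$, where $\tilde V=V+b(V)\partial_t$ is the horizontal lift of $V$. The volume density of $\bar g$ is $dt\,d\mu_g$, and the coefficients of $\nu$ do not depend on $t$. So the level sets have mean curvature $H=\dv V$ and weighted mean curvature $H+\nu(\psi)=h$. The flow of $u\nu$ carries level sets to level sets. The formula for the variation of weighted mean curvature under this flow is \eqref{eq:jacobi}, because $\nu(h)=V(h)$.

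Next, we use the Gauss equation and the decomposition of the Laplacian:
\begin{align*}
2\big(|A|^2+\Ric_{\bar g}(\nu,\nu)\big)&=R_{\bar g}-R_{g^b}+|A|^2+H^2,\\
\bar D^2\psi(\nu,\nu)&=\bar\Delta\psi-\Delta_\Sigma\psi-H\nu(\psi).
\end{align*}
Together with $|\bar D\psi|^2=|D_\Sigma\psi|^2+\nu(\psi)^2$, they give
\begin{equation}\label{eq:gauss}
2\big(|A|^2+(\Ric_{\bar g}-\bar D^2\psi)(\nu,\nu)\big)=R_{\bar g,\psi}-R_{g^b,\psi}+|A|^2+h^2 .
\end{equation}
Finally, $\psi^b=\psi+\log u$, so
\[
R_{g^b,\psi^b}=R_{g^b,\psi}-2u^{-1}\big(\Delta_\Sigma u+\langle D_\Sigma\psi,D_\Sigma u\rangle\big)+|D_\Sigma\log u|^2 .
\]
Substituting \eqref{eq:jacobi}, \eqref{eq:gauss} and \eqref{eq:kk} yields \eqref{eq:identity}.
\end{proof}

The next proof follows the usual argument for exact forms; compare \cite{SY81,OAI2}.

\begin{proposition}\label{prop:exist}
Let $\omega$ be a smooth $1$-form on $M$, and let $\alpha,\kappa>0$. There is $\phi\in C^\infty(M)$ with $|\phi|<\pi\kappa/(2\alpha)$ such that the form $b=\omega+d\phi$ satisfies
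\begin{equation}\label{eq:pde}
h=\kappa\tan(\alpha\phi/\kappa).
\end{equation}
For this form,
\begin{equation}\label{eq:Vh}
V(h)=\alpha\Big(1+\frac{h^2}{\kappa^2}\Big)V(\phi),\qquad
V(\phi)=\frac{\langle b,b-\omega\rangle}{W}=W-W^{-1}-\omega(V).
\end{equation}
\end{proposition}

\begin{proof}
The identities \eqref{eq:Vh} follow directly from \eqref{eq:pde}. To solve \eqref{eq:pde}, replace $\omega$ by $s\omega$ with $s\in[0,1]$. For $s=0$ the function $\phi=0$ is a solution. The equation is elliptic, and its linearization has zeroth order coefficient at most $-\alpha$. The linearization is therefore invertible, and the set of $s$ for which there is a solution is open. To see that it is closed, we estimate a solution $\phi$. Constants $C$ are positive and independent of $s$ and $\phi$.

At a maximum point of $\phi$ we have $d\phi=0$ and $D^2\phi\le0$. At that point, ellipticity gives
\[
\kappa\tan(\alpha\phi/\kappa)\le\dv_\psi\Big(\frac{s\omega^\sharp}{\sqrt{1+s^2|\omega|^2}}\Big)\le C .
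\]
The same argument applies at a minimum point. So $\phi$ takes values in a fixed compact subinterval of $(-\pi\kappa/(2\alpha),\pi\kappa/(2\alpha))$.

The map $(x,t)\mapsto(x,t-\phi(x))$ preserves $\psi$, and it is an isometry from $\bar g$ to $g+(dt-s\omega)^2$. Hence $|\Ric_{\bar g}-\bar D^2\psi|\le C$. At a minimum point of $u$, equation \eqref{eq:jacobi} gives $V(h)\le C$. By \eqref{eq:Vh}, at that point
\[
W-1-|\omega|\le V(\phi)\le C/\alpha .
\]
This bounds $\max W$, and thus $|d\phi|$. The equation is now uniformly elliptic and in divergence form. The H\"older estimate for the gradient \cite[Theorem 13.1]{GT} and Schauder theory bound all derivatives of $\phi$. This proves closedness.
\end{proof}

We use two choices of the parameters. The first is adapted to small forms.

\begin{corollary}\label{cor:small}
Let $\alpha,a>0$, and let $\omega$ be a smooth $1$-form with $|\omega|_g^2\le a$. There is $\phi\in C^\infty(M)$ with $\phi^2\le\pi^2a/(8\alpha)$ such that $b=\omega+d\phi$ satisfies
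\[
R_{g^b,\psi^b}\ge R_{g,\psi}-\tfrac12|d\omega|_g^2+\alpha\Big(\log\frac{\det g^b}{\det g}-|\omega|_g^2\Big).
\]
\end{corollary}

\begin{proof}
Apply Proposition \ref{prop:exist} with $\kappa^2=\alpha a/2$. This gives the bound on $\phi$. Since $\langle b,b-\omega\rangle\ge-|\omega|^2/4$ and $W\ge1$, we have $V(\phi)\ge-a/4$. Thus
\[
h^2+2V(h)=2\alpha V(\phi)+h^2\Big(1+\frac4aV(\phi)\Big)\ge2\alpha V(\phi).
\]
Now $W-W^{-1}\ge\log W^2$ and $|V|^2=1-W^{-2}\le\log W^2$. Therefore
\[
2V(\phi)\ge2(W-W^{-1})-|V|^2-|\omega|^2\ge\log W^2-|\omega|^2 .
\]
The claim follows from \eqref{eq:identity}, since $db=d\omega$.
\end{proof}

The second choice is needed only for bands. It is a graph version of the $\mu$-bubble estimate, in the spirit of \cite{OAI1,WZ26}.

\begin{corollary}\label{cor:exact}
Suppose that $\dim M=n+1\ge3$. Let $\vartheta=1$, or let $\psi=0$ and $\vartheta=(n+1)/n$. Given $z\in C^\infty(M)$ and $\ell,\eps>0$, there are a metric $g'\ge g$ and smooth functions $\psi'$, $z'$ such that $|z'-z|<\ell$, $|dz'|_{g'}\le\eps$, and
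\[
R_{g',\psi'}\ge R_{g,\psi}-\frac{\pi^2}{\vartheta\ell^2}\qquad\text{wherever }|dz|_g\le1 .
\]
\end{corollary}

\begin{proof}
Apply Proposition \ref{prop:exist} with $\omega=\eps^{-1}dz$, $\kappa=\pi/(\vartheta\ell)$ and $\alpha=\eps\vartheta\kappa^2/2$. Put $(g',\psi')=(g^b,\psi^b)$ and $z'=z+\eps\phi$. Then $|z'-z|<\ell$. Also $dz'=\eps b$ and $|b|_{g'}\le1$. Where $|dz|_g\le1$, we have $V(\phi)\ge-|V|/\eps$, and so
\[
2V(h)\ge-\vartheta(\kappa^2+h^2)|V|\ge-\frac{\pi^2}{\vartheta\ell^2}-\vartheta|V|h^2 .
\]
By \eqref{eq:identity}, it remains to check that
\begin{equation}\label{eq:kato}
h^2+|A|^2+|D_\Sigma\log u|^2\ge\vartheta|V|h^2 .
\end{equation}
This is clear if $\vartheta=1$ or $V=0$. Otherwise $\psi=0$, so $h=H$. Since $b$ is exact, $\partial_t$ is parallel for $\bar g$. Its tangential part is $\sqrt{1-u^2}\,e_1$ for a unit vector $e_1$. Differentiating $u=\langle\nu,\partial_t\rangle$ gives $|D_\Sigma\log u|^2\ge(u^{-2}-1)A_{11}^2$. By Cauchy--Schwarz,
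\[
|A|^2+|D_\Sigma\log u|^2\ge u^{-2}A_{11}^2+\sum_{i=2}^{n+1}A_{ii}^2\ge\frac{H^2}{n+u^2}.
\]
Since $n\ge2$,
\[
1+\frac1{n+u^2}\ge\frac{n+1}{n+u^2}\ge\vartheta\Big(1-\frac{u^2}{2}\Big)\ge\vartheta\sqrt{1-u^2}=\vartheta|V| .
\]
This proves \eqref{eq:kato}.
\end{proof}

\section{A stretching theorem for homogeneous targets}\label{sec:stretch}

Let $G$ be a compact Lie group with a bi-invariant metric. Let $N=G/K$ carry the metric $g_N$ for which $G\to N$ is a Riemannian submersion. Such a space is called \emph{normal homogeneous}. The goal of this section is the following theorem, in which $|df|_g^2=\tr_g f^*g_N$.

\begin{theorem}\label{thm:normal}
Let $N$ be normal homogeneous with $\Ric_N\le g_N$. Let $M$ be closed, let $f:M\to N$ be smooth, and suppose that $R_{g,\psi}>|df|_g^2+\sigma$, where $\sigma\in C^0(M)$. Then for every $\eps>0$ there are $g'\ge g$, $\psi'$ and $f'$ homotopic to $f$, all smooth, such that $R_{g',\psi'}>\sigma$ and $f'$ is $\eps$-Lipschitz for $g'$.
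\end{theorem}

For $y\in N$, let $P_y:\mathfrak g\to T_yN$ send an element of the Lie algebra to the value at $y$ of the Killing field it generates. Let $\theta_y:T_yN\to\mathfrak g$ be the adjoint of $P_y$. Since the metric is normal, $\theta_y$ is an isometric embedding, $P_y\theta_y$ is the identity, and $P_y$ does not increase lengths. Fix an orthonormal basis $\xi_1,\dots,\xi_r$ of $\mathfrak g$ and write $\theta=\sum_a\theta_a\xi_a$. Then $\theta_a$ is the $1$-form dual to the Killing field $Y_a=P\xi_a$, and
\begin{equation}\label{eq:frame}
\sum_{a=1}^r\theta_a\otimes\theta_a=g_N .
\end{equation}
Fix also a constant $c$ with $|[\xi,\xi']|\le c|\xi||\xi'|$ on $\mathfrak g$.

\begin{lemma}\label{lem:curl}
Let $f:M\to N$ be smooth. For a $g$-orthonormal frame $e_i$, put $f_i=df(e_i)$ and $\mathcal K(f)=\sum_{i,j}\langle R^N(f_i,f_j)f_j,f_i\rangle$. If $\Ric_N\le g_N$, then
\[
\frac12\sum_a|f^*d\theta_a|_g^2=\mathcal K(f)\le|f^*g_N|_g^2 .
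\]
\end{lemma}

\begin{proof}
Let $v,w\in T_yN$, and extend $w$ to be parallel along the geodesic with velocity $v$. By \eqref{eq:frame}, $\sum_a\langle Y_a,w\rangle^2$ is constant along this geodesic. Each $Y_a$ is a Jacobi field. Differentiating twice, we find
\[
\sum_a\langle\nabla_vY_a,w\rangle^2=\sum_a\langle Y_a,w\rangle\langle R^N(Y_a,v)v,w\rangle=\langle R^N(w,v)v,w\rangle .
\]
In particular, $N$ has nonnegative sectional curvature. The asserted equality follows because $d\theta_a(v,w)=2\langle\nabla_vY_a,w\rangle$.

For the inequality, choose the frame so that the $f_i$ are orthogonal, and put $\mu_i=|f_i|$. Let $K_{ij}\ge0$ be the sectional curvature of the plane spanned by $f_i$ and $f_j$, with $K_{ij}=0$ if they do not span a plane. Then $\sum_jK_{ij}\le1$, and hence
\[
\mathcal K(f)=\sum_{i,j}K_{ij}\mu_i^2\mu_j^2\le\sum_{i,j}K_{ij}\frac{\mu_i^4+\mu_j^4}{2}\le\sum_i\mu_i^4 .\qedhere
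\]
\end{proof}

\begin{lemma}\label{lem:move}
Let $\zeta:M\to\mathfrak g$ be smooth, and put $f'(x)=\exp(\zeta(x))\cdot f(x)$. Then $f'$ is homotopic to $f$, and for every tangent vector $v$,
\[
|df'(v)|\le|f^*\theta(v)+d\zeta(v)|+c\,|\zeta|\,|d\zeta(v)| .
\]
\end{lemma}

\begin{proof}
A homotopy is given by $\exp(s\zeta)\cdot f$. Let $J=\int_0^1\Ad(\exp(-s\zeta))\,ds$. By the formula for the differential of the exponential map,
\[
df'(v)=\exp(\zeta)_*\,P_{f(x)}\big(f^*\theta(v)+J\,d\zeta(v)\big).
\]
Neither $\exp(\zeta)_*$ nor $P_{f(x)}$ increases lengths. Since $\Ad$ acts by isometries, $|J\xi-\xi|\le c|\zeta||\xi|$ for all $\xi\in\mathfrak g$.
\end{proof}

We now introduce the inequality which is preserved by the iteration. For a symmetric $2$-tensor $X$ with $0\le X<g$, let $x_i\in[0,1)$ be its eigenvalues with respect to $g$, and put
\[
E_g(X)=\log\frac{\det g}{\det(g-X)}=-\sum_i\log(1-x_i).
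\]
This quantity is increasing in $X$. The function $\sigma$ is fixed for the rest of the section.

\begin{definition}
Let $\alpha,T>0$. A triple $(g,\psi,f)$ is \emph{$(\alpha,T)$-admissible} if
\[
Tf^*g_N<g\qquad\text{and}\qquad R_{g,\psi}>\sigma+\alpha E_g(Tf^*g_N)
\]
at every point of $M$.
\end{definition}

The next proposition increases $T$ by a relative amount of order $\eta$, while the product $\alpha T$ decreases only by a relative amount of order $\eta^3$.

\begin{proposition}\label{prop:step}
Assume that $\Ric_N\le g_N$. Let $0<\eta\le\gamma\le\frac12$, and put
\[
q=\frac1{1-\gamma\eta},\qquad C_0=6c^2r .
\]
Suppose that $(g,\psi,f)$ is $(\alpha,T)$-admissible and $(1-\gamma)\alpha T\ge1$. Then there is an $(\alpha',T')$-admissible triple $(g',\psi',f')$ with $g'\ge g$ and $f'$ homotopic to $f$, where
\[
\alpha'=\frac\alpha q,\qquad T'=\frac{qT}{1+C_0\eta^3}.
\]
\end{proposition}

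\begin{proof}
Note that $1\le q\le2$ and $(1-\eta)q\le1$. Put $X=Tf^*g_N$ and
\[
\omega_a=\sqrt{\eta qT}\,f^*\theta_a,\qquad\text{so that}\qquad\sum_a\omega_a\otimes\omega_a=\eta qX .
\]
Since $X<g$, we have $|\omega_a|_g^2\le\eta q$ for each $a$.

\smallskip
\emph{Step 1: the new metric.} Starting from $(g_0,\psi_0)=(g,\psi)$, apply Corollary \ref{cor:small} successively to $\omega_1,\dots,\omega_r$, with the constants $\alpha'$ and $\eta q$. Thus $(g_a,\psi_a)$ is the stretching of $(g_{a-1},\psi_{a-1})$ along $b_a=\omega_a+d\phi_a$. This is possible because norms of forms do not increase when the metric is enlarged. Put $(g',\psi')=(g_r,\psi_r)$. Then
\begin{equation}\label{eq:newmetric}
g'=g+\sum_ab_a\otimes b_a,\qquad\phi_a^2\le\frac{\pi^2\eta q}{8\alpha'} .
\end{equation}
Add the $r$ curvature inequalities. The determinants telescope, and we obtain
\[
R_{g',\psi'}\ge R_{g,\psi}-\frac12\sum_a|d\omega_a|_g^2+\alpha'\Big(\log\frac{\det g'}{\det g}-\eta q\tr_gX\Big).
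\]
By Lemma \ref{lem:curl} and the assumption $1/T\le(1-\gamma)q\alpha'$,
\[
\frac12\sum_a|d\omega_a|_g^2\le\frac{\eta q}T|X|_g^2\le\alpha'(1-\gamma)\eta q^2|X|_g^2 .
\]
Admissibility of $(g,\psi,f)$ now gives
\begin{equation}\label{eq:gain}
\frac{R_{g',\psi'}-\sigma}{\alpha'}>\log\frac{\det g'}{\det g}+qE_g(X)-\eta q\tr_gX-(1-\gamma)\eta q^2|X|_g^2 .
\end{equation}

\smallskip
\emph{Step 2: an elementary inequality.} For $0\le x<1$, we claim that
\begin{equation}\label{eq:scalar}
-q\log(1-x)-\eta qx-(1-\gamma)\eta q^2x^2\ge-\log\big(1-(1-\eta)qx\big).
\end{equation}
Expand the left side minus the right side in powers of $x$. The coefficient of $x$ is zero. Since $1/q=1-\gamma\eta$, the coefficient of $x^2$ is
\[
\frac{q^2}2\Big(1-\gamma\eta-2(1-\gamma)\eta-(1-\eta)^2\Big)=\frac{q^2}2\,\eta(\gamma-\eta)\ge0 .
\]
For $j\ge3$, the coefficient of $x^j$ is $\big(q-(1-\eta)^jq^j\big)/j\ge0$. This proves \eqref{eq:scalar}. Applying it to the eigenvalues of $X$ in \eqref{eq:gain}, we get
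\begin{equation}\label{eq:gain2}
R_{g',\psi'}>\sigma+\alpha'\log\frac{\det g'}{\det\big(g-(1-\eta)qX\big)} .
\end{equation}

\smallskip
\emph{Step 3: the new map.} Write $\omega=\sum_a\omega_a\xi_a$, $b=\sum_ab_a\xi_a$ and $\phi=\sum_a\phi_a\xi_a$. Define
\[
\zeta=\sqrt{\frac\eta{qT}}\;\phi,\qquad f'=\exp(\zeta)\cdot f .
\]
By \eqref{eq:newmetric}, and since $q\le2$ and $\alpha T\ge1$,
\[
|\zeta|^2\le\frac{\pi^2r\eta^2q}{8\alpha T}\le3r\eta^2 .
\]
Fix a tangent vector $v$, and evaluate all forms on $v$. By Lemma \ref{lem:move} and Cauchy--Schwarz,
\begin{align*}
\eta qT\,|df'|^2&\le\big(|\omega+\eta\,d\phi|+c\eta|\zeta||d\phi|\big)^2\\
&\le\big(1+2c^2\eta|\zeta|^2\big)\Big(|\omega+\eta\,d\phi|^2+\frac\eta2|d\phi|^2\Big).
\end{align*}
The first factor is at most $1+C_0\eta^3$. Since $\eta\le\frac12$ and $d\phi=b-\omega$, the second factor is at most
\[
|(1-\eta)\omega+\eta b|^2+\eta(1-\eta)|b-\omega|^2=(1-\eta)|\omega|^2+\eta|b|^2 .
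\]
Dividing by $\eta(1+C_0\eta^3)$, we conclude that
\[
T'f'^*g_N\le(1-\eta)qX+\sum_ab_a\otimes b_a .
\]
When this is subtracted from \eqref{eq:newmetric}, the forms $b_a$ cancel:
\[
g'-T'f'^*g_N\ge g-(1-\eta)qX>0 .
\]
Hence $T'f'^*g_N<g'$, and $E_{g'}(T'f'^*g_N)$ is at most the logarithm in \eqref{eq:gain2}. So the new triple is $(\alpha',T')$-admissible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:normal}]
By compactness, there is $\gamma\in(0,\frac12]$ with
\[
R_{g,\psi}>\sigma+(1-\gamma)^{-2}|df|_g^2 .
\]
As $T\to0$, the function $T^{-1}E_g(Tf^*g_N)$ converges uniformly to $|df|_g^2$. So $(g,\psi,f)$ is $(\alpha_0,T_0)$-admissible for some $\alpha_0,T_0>0$ with $\alpha_0T_0=(1-\gamma)^{-2}$.

Choose a positive integer $L$ with $(1-\gamma)e^{\gamma L}T_0\ge\eps^{-2}$. Then choose an integer $j\ge1/\gamma$ with $e^{-C_0L/j^2}\ge1-\gamma$, and put $\eta=1/j$. We apply Proposition \ref{prop:step} a total of $Lj$ times. After $i\le Lj$ steps the parameters satisfy
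\[
\alpha_iT_i=(1-\gamma)^{-2}(1+C_0\eta^3)^{-i}\ge(1-\gamma)^{-2}e^{-C_0L/j^2}\ge(1-\gamma)^{-1},
\]
so every step is allowed. Since $q\ge e^{\gamma\eta}$, we have
\[
T_{Lj}\ge(1-\gamma)e^{\gamma L}T_0\ge\eps^{-2}.
\]
The final triple is admissible and $E_{g'}\ge0$. It therefore satisfies $f'^*g_N<\eps^2g'$ and $R_{g',\psi'}>\sigma$.
\end{proof}

\section{Splittings arising from the equality case}\label{sec:equality}

Theorem \ref{thm:normal} applies to all metrics and all maps in a homotopy class, with no Lipschitz constraint. In the equality case we may therefore vary both freely. The functional we use is Perelman's eigenvalue \cite{Perelman} coupled to the energy density, as in M\"uller \cite{Muller}.

\begin{proposition}\label{prop:equality}
Let $N$ be normal homogeneous with $\Ric_N\le g_N$. Let $M$ be closed, and let $f:M\to N$ be smooth and not flexible. If $R_{g,\psi}\ge|df|_g^2$, then $\psi$ is constant, $\nabla df=0$, and $\Ric_g=f^*g_N$.
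\end{proposition}

\begin{proof}
For a metric $\tilde g$ and a smooth map $\tilde f$ homotopic to $f$, let $\lambda(\tilde g,\tilde f)$ be the lowest eigenvalue of
\[
L_{\tilde g,\tilde f}=-4\Delta_{\tilde g}+R_{\tilde g}-|d\tilde f|_{\tilde g}^2 .
\]
For every smooth function $\tilde\psi$,
\begin{equation}\label{eq:ground}
L_{\tilde g,\tilde f}\,e^{\tilde\psi/2}=\big(R_{\tilde g,\tilde\psi}-|d\tilde f|_{\tilde g}^2\big)e^{\tilde\psi/2}.
\end{equation}
Suppose that $\lambda(\tilde g,\tilde f)>0$. Take $e^{\tilde\psi/2}$ to be a first eigenfunction, and apply Theorem \ref{thm:normal} with $\sigma=\lambda(\tilde g,\tilde f)/2$. After a fixed rescaling, this shows that $f$ is flexible. Hence $\lambda(\tilde g,\tilde f)\le0$ for all such pairs.

By \eqref{eq:ground}, we have $L_{g,f}e^{\psi/2}\ge0$. Integrating against a positive first eigenfunction shows that $\lambda(g,f)=0$ and $L_{g,f}e^{\psi/2}=0$. In other words,
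\begin{equation}\label{eq:equal}
R_g-2\Delta\psi-|D\psi|^2=|df|^2 .
\end{equation}
Thus $(g,f)$ maximizes $\lambda$, and $e^{\psi/2}$ is its first eigenfunction. This eigenvalue is simple, so it is differentiable in $(g,f)$. Normalize $\int_Me^\psi d\mu_g=1$, and let $\tau(f)$ denote the tension field. Perelman's variation formula \cite[Section 1]{Perelman} and the first variation of energy give
\[
\delta\lambda=\int_M\Big(-\big\langle\Ric_g-D^2\psi-f^*g_N,\,\delta g\big\rangle+2\big\langle\tau(f)+df(D\psi),\,\delta f\big\rangle\Big)e^\psi d\mu_g .
\]
Consequently,
\begin{equation}\label{eq:EL}
\Ric_g-D^2\psi=f^*g_N,\qquad\tau(f)+df(D\psi)=0 .
\end{equation}
Subtracting \eqref{eq:equal} from the trace of the first equation gives $\Delta\psi+|D\psi|^2=0$. So $\psi$ is constant. By \eqref{eq:EL}, $f$ is harmonic and $\Ric_g=f^*g_N$. The Bochner formula of Eells--Sampson \cite{ES64} and Lemma \ref{lem:curl} yield
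\[
\tfrac12\Delta|df|^2=|\nabla df|^2+|f^*g_N|^2-\mathcal K(f)\ge|\nabla df|^2 .
\]
Integration over $M$ gives $\nabla df=0$.
\end{proof}

\section{Proof of Main Theorems}

We use the standard fact that a compact symmetric space $(N,g_N)$ is normal homogeneous; see \cite[Chapter 7]{Besse}. Its Ricci tensor is parallel, nonnegative and invariant under isometries. So, for $\delta>0$,
\[
g_\delta=\Ric_N+\delta g_N
\]
is again a symmetric metric. It has the same Levi-Civita connection and Ricci tensor as $g_N$, and thus $\Ric_{g_\delta}\le g_\delta$. If $\Ric_N>0$, the same holds for $\delta=0$.

\subsection{Proof of Theorem \ref{thm:rigid}}

Since $f$ is $1$-Lipschitz, the endomorphism $df\circ df^*$ of $T_{f(x)}N$ is at most the identity. Hence
\begin{equation}\label{eq:chain}
\tr_gf^*\Ric_N=\tr(\Ric_N\circ\,df\circ df^*)\le R_N\le R_{g,\psi}.
\end{equation}
Apply Proposition \ref{prop:equality} with the metric $\Ric_N$ on $N$. We find that $\psi$ is constant, $\nabla df=0$, and $\Ric_g=f^*\Ric_N$. Taking the trace shows that equality holds throughout \eqref{eq:chain}. Since $\Ric_N>0$, it follows that $df\circ df^*$ is the identity. So $f$ is a Riemannian submersion onto $(N,g_N)$.

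The distribution $\ker df$ and its orthogonal complement are parallel. Therefore $f$ is locally the projection of a Riemannian product. The fibers are Ricci-flat because $\Ric_g=f^*\Ric_N$.

Each horizontal leaf is complete, so $f$ restricts to a Riemannian covering from the leaf to $N$. If $N$ is simply connected, these coverings are isometries. Let $F$ be a fiber. The map $N\times F\to M$ which sends $(y,x)$ to the point over $y$ on the leaf through $x$ is then a bijective local isometry. \qed

\subsection{Proof of Theorem \ref{thm:stretch}}

By compactness, $R_{g,\psi}>\tr_gf^*g_\delta+\sigma$ for some $\delta>0$. Apply Theorem \ref{thm:normal} to $(N,g_\delta)$, with $\eps\sqrt\delta$ in place of $\eps$. Since $g_N\le\delta^{-1}g_\delta$, the resulting map is $\eps$-Lipschitz for $g_N$. \qed

\subsection{Proof of Theorem \ref{thm:homotopy}}

The coarse input is the following theorem. It is proved in \cite[Theorem 1.1]{OAI2} for $n\ge4$ and in \cite{OAI3} for $n=3$.

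\begin{theorem}[OpenAI]\label{thm:width}
For $n\ge3$ there is a constant $C_n$ with the following property. If $(M^n,g)$ is complete and connected, without boundary, and $-4\Delta_g+R_g\ge1$ as a quadratic form, then there is a continuous map from $M$ to a simplicial complex of dimension at most $n-2$ all of whose fibers have diameter at most $C_n$.
\end{theorem}

Suppose that $f$ is flexible. For any $\eps>0$, choose $(g_1,\psi_1)$ with $R_{g_1,\psi_1}\ge2$ and an $\eps$-Lipschitz map $f'$ homotopic to $f$. Apply Theorem \ref{thm:stretch} to $\varphi:M\to\T^m$, with a flat metric on the torus and $\sigma=1$. We obtain $(g',\psi')$ with $R_{g',\psi'}>1$, and a $2\eps$-Lipschitz map $\Phi:(M,g')\to Z=N\times\T^m$ homotopic to $(f,\varphi)$.

The function $e^{\psi'/2}$ is a positive supersolution of $-4\Delta_{g'}+R_{g'}-1$. So Theorem \ref{thm:width} provides a map $p:M\to Q$ to a complex of dimension at most $n-2$. Since $M$ is compact, we may assume that $Q$ is finite. After subdivision, we may also assume that the preimage $U_v$ of the open star of each vertex $v$ has diameter less than $C_n+1$. Finally, replace $Q$ by the union of the closed simplices whose interiors meet $p(M)$, and choose points $x_v\in U_v$.

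Fix, independently of $\eps$, an embedding of $Z$ in a Euclidean space and a retraction $\rho$ of a tubular neighborhood onto $Z$. Let $\Psi$ be the map from $Q$ to that Euclidean space which is affine on simplices and sends $v$ to $\Phi(x_v)$. If $p(x)$ is interior to a simplex, then $x\in U_v$ for each vertex $v$ of that simplex. So $\Psi$ maps the whole simplex into a ball of radius $O(\eps)$ about $\Phi(x)$. For small $\eps$, the map $\rho\circ\Psi:Q\to Z$ is therefore defined, and
\[
\rho\big((1-s)\Phi+s\,\Psi\circ p\big),\qquad s\in[0,1],
\]
is a homotopy from $\Phi$ to a map which factors through $Q$. This contradicts the hypothesis.

For the last assertion, take $m=0$ and $N=S^{n-1}$. Every map to $S^{n-1}$ from a complex of dimension at most $n-2$ is null-homotopic. So a map which is not null-homotopic is not flexible. Theorem \ref{thm:rigid} gives $M=S^{n-1}\times F$, where $F$ is a closed connected $1$-manifold. \qed

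\begin{remark}
By Theorem \ref{thm:homotopy}, the identity map of $N$ is not flexible when $\dim N\ge3$. Taking $M=N$, $f=\mathrm{id}$ and $\psi=0$ shows that the term $\tr_gf^*\Ric_N$ in Theorem \ref{thm:stretch} cannot be multiplied by a constant less than $1$.
\end{remark}

\subsection{Proof of Theorem \ref{thm:band}}

Here the coarse input is the cube inequality of Bi--Zhu. The following statement is contained in \cite[Theorem B]{BZ26}, with the base a point and $\lambda=-1$ in their notation.

\begin{theorem}[Bi--Zhu]\label{thm:cube}
Let $(X^j,g)$ be a compact oriented manifold with boundary, and suppose that $R_{g,\psi}\ge\sigma_1$ for a constant $\sigma_1$. Suppose that there is a smooth map $(X,\partial X)\to([-1,1]^j,\partial[-1,1]^j)$ of nonzero degree. Let $d_i$ be the distance between the preimages of the $i$-th pair of opposite faces. Then $\sigma_1\le8\pi^2\sum_id_i^{-2}$.
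\end{theorem}

In case (i) put $\psi=0$ and $\vartheta=(n+1)/n$. In case (ii) put $\vartheta=1$. Suppose that the asserted inequality fails. Then there is $\ell>0$ with
\[
\dist(\partial_-M,\partial_+M)>2\ell,\qquad2\sigma_1:=\sigma-\frac{\pi^2}{\vartheta\ell^2}>0 .
\]
By smoothing a distance function, we find $\delta>0$ and $z\in C^\infty(M)$ with $|dz|\le1$ and $\pm z\ge\ell+\delta$ on $\partial_\pm M$. Extend $g$, $\psi$, $f$ and $z$ smoothly to the double $\hat M$ of $M$, keeping $\psi=0$ in case (i). No inequality is required outside $M$.

Let $\eps>0$. Corollary \ref{cor:exact} gives $g_1\ge g$, $\psi_1$ and $z'$ on $\hat M$ such that $|dz'|_{g_1}\le\eps$, $\pm z'>\delta$ on $\partial_\pm M$, and
\[
S:=R_{g_1,\psi_1}-\tr_{g_1}f^*\Ric_N\ge2\sigma_1\quad\text{on }M .
\]
Apply Theorem \ref{thm:stretch} on $\hat M$, with the function $S-\sigma_1$ in place of $\sigma$. We obtain $g'\ge g_1$, $\psi'$ and an $\eps$-Lipschitz map $f'$ homotopic to $f$, such that $R_{g',\psi'}>\sigma_1$ on $M$.

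Consider the map
\[
F=(f',z'):\{x\in M:|z'(x)|<\delta\}\longrightarrow N\times(-\delta,\delta).
\]
It is proper and $2\eps$-Lipschitz for $g'$. Its degree equals that of $(f,\varphi)$, because truncating $z'/\delta$ to $[-1,1]$ gives a map of pairs homotopic to $(f,\varphi)$.

Fix, independently of $\eps$, a coordinate chart $y$ of $N\times(-\delta,\delta)$ with image $\mathbb R^{n+1}$. Choose a regular value $r_0\in(\sqrt{n+1},2\sqrt{n+1})$ of $|y\circ F|$. Let $X$ be a component of $\{|y\circ F|\le r_0\}$ on which $F$ has nonzero degree over the ball $\{|y|\le r_0\}$. Let $\chi:\mathbb R\to[-1,1]$ be smooth and nondecreasing, with $\chi(s)=\pm1$ exactly when $\pm s\ge1$. The functions $\chi(y_i\circ F)$ define a map of nonzero degree from $(X,\partial X)$ to the cube and its boundary.

Along a path in $X$ which joins the preimages of the $i$-th pair of faces, $y_i\circ F$ changes by at least $2$. Hence $d_i\ge c_1/\eps$, where $c_1>0$ depends only on the chart. Theorem \ref{thm:cube} gives
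\[
\sigma_1\le8\pi^2(n+1)c_1^{-2}\eps^2 ,
\]
which is false for small $\eps$. \qed

\end{document}
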